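\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\DeclareFontEncoding{OT2}{}{}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qlbar}{\overline{\Q}_\ell}
\newcommand{\Ubar}{\overline U}
\newcommand{\calC}{\mathcal C}
\newcommand{\calD}{\mathcal D}
\newcommand{\calE}{\mathcal E}
\newcommand{\calH}{\mathcal H}
\newcommand{\calI}{\mathcal I}
\newcommand{\calK}{\mathcal K}
\newcommand{\calR}{\mathcal R}
\newcommand{\calV}{\mathcal V}
\newcommand{\kk}{\mathbf k}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fr}{Fr}
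\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\OO}{O}
\DeclareMathOperator{\Sp}{Sp}
\newcommand{\defi}[1]{\textsf{#1}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Specialization of torsors under abelian varieties in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be the function field of a curve over an infinite finitely generated field of positive characteristic. We prove that a torsor under an abelian variety over $K$ is trivial if it is trivial over the completion at every closed point of the curve. So the Tate--Shafarevich group studied by Sa\"idi and Tamagawa vanishes in positive characteristic, and the question of Graber, Harris, Mazur and Starr on families of genus one curves has a positive answer over global function fields. The proof rests on an unconditional bound for the Mordell--Weil rank along suitable curves in a variety over a finite field.
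\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a smooth geometrically connected curve over a field $k$, and let $A$ be an abelian variety over $K=\kk(C)$. The closed points of $C$ define a Tate--Shafarevich group
\[
	\Sha(C,A):=\ker\Big(\HH^1(K,A)\to\prod_{c\in C}\HH^1(K_c,A)\Big),
\]
where $K_c$ is the completion of $K$ at $c$. A nonzero element gives a family of torsors over $C$ that has a rational point on every closed fiber, but no section. When $k$ is finite and $C$ is projective this is the classical Tate--Shafarevich group. It can be nonzero, and its finiteness is a form of the Tate conjecture for divisors.

When $k$ is infinite and finitely generated, Hilbert's irreducibility theorem suggests that a nontrivial torsor should have a nontrivial fiber. Graber, Harris, Mazur and Starr proved a geometric statement of this kind: a family of torsors over a complex variety has a section if it has one over a very general curve of a suitable type \cite{GHMS05}. They asked whether the arithmetic statement holds for families of genus one curves over a number field \cite{GHMS04}. Sa\"idi and Tamagawa \cite{ST} studied $\Sha(C,A)$ over all infinite finitely generated fields. Away from the characteristic, they proved that its $N$-torsion is finite for each $N$, and that the group is finite when $A$ is isotrivial. They also conjectured that their discrete Selmer group equals $A(K)$, and showed that this follows from the finiteness of one primary component of $\Sha(C,A)$ (\cite[Conjecture E and Proposition G]{ST}; see \cite[Section 3]{ST} for arbitrary characteristic). Finiteness theorems for commutative groups defined over $k$ were obtained by Harari and Szamuely \cite{HS} in characteristic zero, and in \cite{TS26} over global function fields.

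The difficulty is that a fiber of $A$ may have more rational points than $A$ itself, and a new point can trivialize a torsor. If $k$ has transcendence degree at least $2$ over $\F_p$, one can vary the closed point in a family over an infinite constant field. Ranks can then be controlled by Ambrosi's theorem on Galois generic points \cite{Amb}, as in work of Keller \cite{Kel}. If $k$ is a global function field, the constant field is finite and such points are not available. Root numbers can also force ranks to jump, as shown by Conrad, Conrad and Helfgott \cite{CCH} under the parity conjecture.

We prove that $\Sha(C,A)$ is zero for every $A$ whenever $k$ is infinite, finitely generated and of characteristic $p>0$. This includes the $p$-primary part. The main case is that of a global function field. The question over number fields is not settled here.

\subsection{Statement of the results}

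\begin{Theorem}\label{thm:Sha}
Let $k$ be an infinite finitely generated field of positive characteristic, let $C/k$ be a smooth geometrically connected curve and let $A$ be an abelian variety over $K=\kk(C)$. For every finite subgroup $H\subset\HH^1(K,A)$ there are infinitely many closed points $c\in C$ such that $H\to\HH^1(K_c,A)$ is injective. In particular, $\Sha(C,A)=0$.
\end{Theorem}

This supplies, in positive characteristic, the finiteness from which Sa\"idi and Tamagawa deduce their conjecture. By Hensel's lemma it also gives the following.

\begin{Corollary}\label{cor:GHMS}
With $k$ and $C$ as above, let $X\to C$ be a proper morphism whose generic fiber is a smooth genus one curve, or more generally a torsor under an abelian variety. If $X(L)\to C(L)$ is surjective for every finite extension $L/k$, then $X\to C$ has a section.
\end{Corollary}

\subsection{Varieties over finite fields}

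In Section~\ref{sec:torsors} we deduce Theorem~\ref{thm:Sha} from the next result. It says that over a finite field a nontrivial torsor is still detected on a curve, although no curve is very general.

\begin{Theorem}\label{thm:curves}
Let $U$ be a smooth connected variety of dimension at least $2$ over a finite field, and let $u$ be a nonconstant regular function on $U$. Let $V_1,\dots,V_s$ be torsors under an abelian scheme $A/U$, none of which has a $\kk(U)$-point. Then there is an integral curve $D\subset U$, on which $u$ is nonconstant, such that no $V_i$ has a $\kk(D)$-point.
\end{Theorem}

\subsection{Mordell--Weil ranks}

Suppose $U$ has dimension $n\ge2$ and its constant field has $q$ elements. Let $B$ be a simple abelian variety over $K=\kk(U)$, and suppose that $\End(B)\otimes\Q$ has center $F$ and dimension $\delta^2$ over $F$. The order of vanishing of $L(U,V_\ell B,z)$ at $z=q^{1-n}$ has the form $\delta\,[F:\Q]\,r(B)$ for an integer $r(B)$ (Lemma~\ref{lem:endo}). We say that $B$ is \defi{odd} if $r(B)$ is odd. The following is proven in Section~\ref{sec:points}.

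\begin{Theorem}\label{thm:rank}
Let $A/U$ be an abelian scheme. Let $B$ be the product of the odd simple factors of $A_K$, one from each isogeny class. Then the integral curves $D\subset U$ such that
\[
	\rank A(\kk(D))\le\rank A(K)+\rank\Hom_K(B,A)
\]
have Zariski dense union.
\end{Theorem}

The proof has three steps. In Section~\ref{sec:monodromy} we show that the variable part of the cohomology of a complete intersection curve has large monodromy. We do this by Katz's method of moments \cite{Katz}, together with Larsen's conjecture, proven by Guralnick and Tiep \cite{GT}. It follows that only parity can force a new Frobenius invariant class on every such curve. In Section~\ref{sec:parity} we determine this parity on a reducible curve, and correct it by replacing $U$ with the total space of an abelian scheme over $U$. Because of the zero section, this base change kills no torsor. In Section~\ref{sec:points} we use Morrow's variational Tate theorem \cite{Morrow} to extend rational points from a curve carrying no new invariant class. The passage from $\ell$-adic to crystalline cohomology there follows Ambrosi \cite{Amb}. At no point do we need to know that invariant classes are algebraic.

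\subsection{Notation}

Let $\F$ be a field with $q$ elements and characteristic $p$, and let $\F_e$ be its extension of degree $e$. A bar denotes base change to $\overline\F$. Throughout, $U$ is a smooth geometrically connected variety of dimension $n\ge2$ over $\F$, with function field $K$.

Fix a prime $\ell\ne p$ and an isomorphism $\Qlbar\simeq\mathbb C$. A \defi{sheaf} is a lisse $\Qlbar$-sheaf unless otherwise stated. We regard the rational Tate module $V_\ell A$ of an abelian scheme as a sheaf. It is pure of weight $-1$. For a sheaf $W$ of weight $-1$ we set $W^*=W^\vee(1)$. We write $\Fr$ for geometric Frobenius and $\Fr_x$ for the Frobenius at a point $x$. The \defi{degree} of an element of a fundamental group is its image in $\operatorname{Gal}(\overline\F/\F)=\widehat\Z$. For an endomorphism $g$ of a vector space $M$, let $\mu(g,M)$ be the multiplicity of $1$ as a root of its characteristic polynomial.

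We use Deligne's results \cite{Weil2} freely. If $W$ is pure of weight $w$, then $\HH^i_c(\Ubar,W)$ has weights at most $w+i$. Moreover $W$ is geometrically semisimple, and the identity component of its geometric monodromy group is semisimple. If $W$ is a sheaf of weights at most $w$ on a curve, then its inertia invariants at a boundary point have weights at most $w$ \cite[1.8.1]{Weil2}.

\begin{Definition}\label{def:r}
For a sheaf $W$ on $U$ that is pure of weight $-1$, set
\[
	r(W):=\mu\big(\Fr,\HH^{2n-1}_c(\Ubar,W)(n-1)\big).
\]
\end{Definition}

By weights, $r(W)$ is the order of vanishing of $L(U,W,z)$ at $z=q^{1-n}$, and it does not change when $U$ is shrunk.

\section{Complete intersection curves}\label{sec:monodromy}

\subsection{The family}\label{subsec:family}

Assume that $U$ is affine, and fix a closed embedding $U\subset\mathbb A^\nu$. Set $m=800$. Let $T$ be the affine space of tuples $f=(f_1,\dots,f_{n-1})$ of polynomials on $\mathbb A^\nu$ with $\deg f_1\le2m$ and $\deg f_i\le m$ for $i>1$. Let $D_f\subset U$ be the zero scheme of $f$, and let $\pi:\calD\to T$ be the universal family. The projection $\calD\to U$ is a vector bundle, so $\kk(\calD)$ is purely transcendental over $K$.

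By Bertini's theorems \cite[Th\'eor\`eme 6.3]{Jou}, a general $D_f$ is a smooth geometrically connected curve, and any given connected finite \'etale cover of $\Ubar$ stays connected over it. The tangent line of $D_f$ at a given point can be prescribed arbitrarily. So if $u\in K\setminus K^p$, then $du$ is nonzero on a general $D_f$. In particular a given nonconstant function is nonconstant on a general $D_f$.

\begin{Lemma}\label{lem:Bertini}
Let $Z\to U$ be a finite morphism. There are a dense open $T'\subset T$ and an integer $N\ge1$ such that, for every closed point $t\in T'$ of degree $1$ modulo $N$, every $\kk(D_t)$-point of $Z$ over $U$ is the restriction of a section of $Z\to U$.
\end{Lemma}

\begin{proof}
As $U$ is normal, sections over a dense open subset extend, so we may shrink $U$. We may then assume that $Z$ is integral and flat over $U$ of degree greater than $1$, and must show that it has no point over $\kk(D_t)$.

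If $\kk(Z)/K$ is purely inseparable, we may assume that some $u\in K\setminus K^p$ has a $p$th root that is regular on $Z$. For general $t$ the function $u$ is not a $p$th power on $D_t$, and we are done. Otherwise we may assume that $Z$ maps to a connected \'etale cover $Z'\to U$ of degree greater than $1$. Let $N$ be the number of geometric components of $Z'$. For general $t$ each of them stays connected over $D_t$. If $\deg t$ is prime to $N$, then Frobenius permutes them transitively over the residue field of $t$. So $Z'\times_UD_t$ is connected and has no section.
\end{proof}

\subsection{The variable cohomology}

Let $W$ be a sheaf on $U$ that is pure of weight $-1$. Let $T^\circ\subset T$ be a dense open subset over which $\pi$ is smooth with geometrically connected fibers, the $R^i\pi_!W$ are lisse, and $W$ has the same geometric monodromy group on each fiber as on $U$. The last condition can be tested on one finite cover, since a compact $\ell$-adic Lie group has open Frattini subgroup \cite[Section 10.6]{Serre}. Only finitely many $W$ will occur, and we use the same $T^\circ$ for all of them.

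\begin{Definition}
Let $\calH(W)=R^1\pi_!W$ on $T^\circ$. It has weights at most $0$. Let $\calH_0(W)$ be its largest quotient of weight $0$, and let $\calV(W)$ be the quotient of $\calH_0(W)$ by its geometric invariants.
\end{Definition}

The stalk of $\calH_0(W)$ is the image of $\HH^1_c$ in $\HH^1$. So Poincar\'e duality gives a perfect pairing $\calH_0(W)\times\calH_0(W^*)\to\Qlbar$. By geometric semisimplicity it is perfect on the geometric invariants, and $\calV(W^*)\simeq\calV(W)^\vee$.

\begin{Proposition}\label{prop:moments}\hfill
\begin{enumerate}
\item The eigenvalues of $\Fr$ on the geometric invariants of $\calH_0(W)$ are, with multiplicity, its eigenvalues of weight $0$ on $\HH_c^{2n-1}(\Ubar,W)(n-1)$.
\item Let $W_1,\dots,W_s$ be geometrically irreducible and pure of weight $-1$, with $s\le400$. The dimension of the geometric invariants of $\calV(W_1)\otimes\dots\otimes\calV(W_s)$ is the number of partitions of $\{1,\dots,s\}$ into pairs $\{i,j\}$ such that $W_i$ and $W_j^*$ are geometrically isomorphic.
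\end{enumerate}
\end{Proposition}

\begin{proof}
Let $Q=q^e$. For $x\in U(\F_e)$ set $\tau_W(x)=\Tr(\Fr_x,W)$, so that $\tau_W(x)=O(Q^{-1/2})$. For $f\in T(\F_e)$ set $Y_x(f)=\mathbf 1_{f(x)=0}-Q^{1-n}$ and
\[
	S_W(f)=\sum_{x\in U(\F_e)}\tau_W(x)Y_x(f).
\]
Choose $f$ uniformly at random. Polynomials of degree at most $m$ take arbitrary values at any $m+1$ points, so any $m+1$ of the $Y_x$ are independent. They have mean $0$ and variance $Q^{1-n}(1-Q^{1-n})$, and their higher moments are $O(Q^{1-n})$.

Expand the product $S_{W_1}\cdots S_{W_s}$ as a sum over $(x_1,\dots,x_s)$, and sort the terms by the partition of $\{1,\dots,s\}$ recording which points coincide. A partition containing a singleton contributes $0$ to the mean. Any other partition, with $j$ blocks, contributes $O(Q^{j-s/2})$. So the mean is
\begin{equation}\label{eq:mean}
	\sum_{\text{pairings}}\ \prod_{\{i,j\}}\Big(Q^{1-n}\sum_{x\in U(\F_e)}\tau_{W_i}(x)\tau_{W_j}(x)\Big)+O(Q^{-1/2}).
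\end{equation}
Since $2s\le m+1$, the same expansion shows that $|S_{W_1}\cdots S_{W_s}|^2$ has bounded mean. The complement of $T^\circ(\F_e)$ has density $O(Q^{-1})$. By Cauchy--Schwarz, \eqref{eq:mean} therefore also gives the mean over $T^\circ(\F_e)$. So far we have not used irreducibility.

For $f\in T^\circ(\F_e)$, apply the trace formula to $D_f$ and to $U$. The terms of top degree cancel, because $\HH^2_c(\overline D_f,W)\simeq\HH^{2n}_c(\Ubar,W)(n-1)$. If $M$ denotes the weight $0$ part of $\HH^{2n-1}_c(\Ubar,W)(n-1)$, we obtain
\begin{equation}\label{eq:S}
	S_W(f)=\Tr(\Fr^e,M)-\Tr(\Fr_f,\calH_0(W))+O(Q^{-1/2}).
\end{equation}

We use two standard facts. The mean over $T^\circ(\F_e)$ of the trace of a sheaf that is pure of weight $0$ is the trace of $\Fr^e$ on its geometric invariants, up to $O(Q^{-1/2})$. And if $\sum\alpha_i^e-\sum\beta_j^e\to0$ as $e\to\infty$, where all $|\alpha_i|=|\beta_j|=1$, then the $\alpha_i$ and the $\beta_j$ agree with multiplicity.

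For $s=1$ the sum in \eqref{eq:mean} is empty, so \eqref{eq:S} gives (1). Hence
\[
	S_W(f)=-\Tr(\Fr_f,\calV(W))+O(Q^{-1/2}).
\]
Up to $O(Q^{-1/2})$, the factor indexed by $\{i,j\}$ in \eqref{eq:mean} is the trace of $\Fr^e$ on $\HH^{2n}_c(\Ubar,W_i\otimes W_j)(n-1)$. This space is a line of weight $0$ if $W_i\simeq W_j^*$ geometrically, and is zero otherwise. Counting eigenvalues gives (2).
\end{proof}

\begin{Corollary}\label{cor:big}
Suppose $W$ is geometrically irreducible. Then $\calV(W)$ is geometrically irreducible of rank greater than $8$. The identity component of its geometric monodromy group is $\Sp$ or $\SO$ if $W\simeq W^*$ geometrically, and is $\SL$ otherwise.
\end{Corollary}

\begin{proof}
Write $\calV=\calV(W)$ and let $\Gamma$ be its geometric monodromy group. The case $s=2$ of the proposition shows that $\calV$ is irreducible under $\Gamma$, and that it is self-dual if and only if $W\simeq W^*$ geometrically. The case $s=400$ gives $(\rank\calV)^{400}\ge200!>8^{400}$. The case $s=8$ shows that $\End_\Gamma(\calV^{\otimes4})$ has dimension $105$ in the self-dual case and $24$ otherwise. These are the dimensions for the ambient group, which is $\OO$ or $\Sp$ in the first case and $\GL$ in the second. By \cite[Theorem 1.4]{GT}, in dimension greater than $6$ a closed subgroup of one of these groups that has reductive identity component and the same endomorphisms of $\calV^{\otimes 4}$ contains the commutator subgroup.
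\end{proof}

\subsection{Removing the eigenvalue $1$}

Now suppose that $W$ is irreducible on $U$. As $\widehat\Z$ is procyclic, $W$ is geometrically a sum of pairwise nonisomorphic irreducible sheaves, which Frobenius permutes cyclically. Let $d$ be their number. They are defined over $\F_d$, and the results above apply to them over that field.

\begin{Proposition}\label{prop:coset}
Let $G$ be the identity component of the geometric monodromy group of $\calV(W)$. Suppose that $g\in\pi_1(T^\circ)$ has degree $1$ modulo $d$ and that $\mu(g,\calV(W))$ is even. Then $\mu(gx,\calV(W))=0$ for some $x\in G$.
\end{Proposition}

\begin{proof}
Number the geometric constituents $W_i$ of $W$ by $i\in\Z/d\Z$, so that $g$ carries $\calV_i=\calV(W_i)$ to $\calV_{i+1}$. For every $x\in G$ we have
\[
	\mu(gx,\calV(W))=\mu((gx)^d,\calV_0).
\]
By Corollary~\ref{cor:big}, exactly one almost simple factor $G_0$ of $G$ acts nontrivially on $\calV_0$. Suppose it also acts nontrivially on $\calV_i$ with $i\ne0$. As representations of the geometric fundamental group, $\End(\calV_0)$ and $\End(\calV_i)$ then both contain $\Qlbar\oplus\Lie G_0$. So $\calV_0\otimes\calV_0^\vee\otimes\calV_i\otimes\calV_i^\vee$ has at least two independent geometric invariants, and Proposition~\ref{prop:moments} forces $W_i\simeq W_0^*$. We take $x\in G_0$ and distinguish two cases.

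Suppose first that $G_0$ acts trivially on all $\calV_i$ with $i\ne0$. Then $(gx)^d$ acts on $\calV_0$ as $g^dx$, and $g^d$ normalizes the image of $G_0$. If this image is $\SL$ or $\Sp$, the coset $g^dG_0$ contains a scalar other than $1$. If it is $\SO$, write $g^d=cy$ with $c$ a scalar and $y\in\OO$. When $c\ne\pm1$, the coset contains an element with all eigenvalues in $\{c,-c\}$. When $c=\pm1$, the element $g^d$ is orthogonal, and
\[
	\det(-g^d)=(-1)^{\mu(g^d,\calV_0)}=1.
\]
So the coset contains $-1$.

Otherwise $W_i\simeq W_0^*$ for a unique $i\ne0$, and $d=2i$. In suitable bases $G_0$ acts on $\calV_0\oplus\calV_i$ by the matrices $(x,x^{-\mathsf T})$ with $x\in\SL$, and it acts trivially on the other summands. Let $b:\calV_0\to\calV_i$ and $a:\calV_i\to\calV_0$ be the matrices of $g^i$. Since $g^i$ normalizes $G_0$, Schur's lemma gives $b=c\,a^{-\mathsf T}$ for a scalar $c$. Thus $(gx)^d$ acts on $\calV_0$ as
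\[
	ax^{-\mathsf T}bx=c\,y^{-\mathsf T}y,\qquad\text{where }y=a^{-\mathsf T}x.
\]
Scaling $y$ does not change this matrix, so we may take $y$ to be any invertible matrix. If $c\ne1$, take $y$ symmetric. Suppose $c=1$. The matrix $y^{-\mathsf T}y$ has determinant $1$ and is conjugate to its inverse, so its multiplicity at $1$ is congruent to $\dim\calV_0$ modulo $2$. By hypothesis $\dim\calV_0$ is then even. An invertible alternating $y$ gives $y^{-\mathsf T}y=-1$.
\end{proof}

\section{Parity}\label{sec:parity}

\subsection{A reducible curve}

We keep the notation of Section~\ref{sec:monodromy}.

\begin{Lemma}\label{lem:reducible}
Let $W_1,\dots,W_s$ be pure of weight $-1$. For every sufficiently large $e$ there is an element $g\in\pi_1(T^\circ)$ of degree $e$ such that $\mu(g,\calH_0(W_i))$ is even for all $i$.
\end{Lemma}

\begin{proof}
Let $X\subset\PP^\nu$ be the closure of $U$. Regard our polynomials as forms on $\PP^\nu$, and extend the $W_i$ by zero to $\PP^\nu$. Beilinson's theorem on singular support \cite[Theorem 1.3]{Bei}, applied to the reductions of lattices in the $W_i$, gives a closed conical subset $\Sigma\subset T^*\PP^\nu$ of dimension at most $\nu$ with the following property. Suppose that $h:Z\to\PP^\nu$ and $\rho:Z\to L$ are morphisms of smooth varieties, and that at a point $z\in Z$ the equation $h^*\xi=\rho^*\eta$, with $\xi\in\Sigma$, has only the zero solution. Then $\rho$ is locally acyclic for each $h^*W_i$ near $z$.

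Call a tuple of $n-1$ forms \defi{transversal} at a common zero $x\in X$ if their differentials at $x$ are independent and their span meets $\Sigma$ only in zero. A general tuple of forms of degree $m$ is transversal at all its zeros on $X$. Indeed, vanishing at $x$ with dependent differentials has codimension $\nu+1$. The nonzero covectors in $\Sigma$, up to scalars, form a set of dimension at most $\nu-1$. For each such $(x,\xi)$, vanishing at $x$ with independent differentials whose span contains $\xi$ has codimension $(n-1)+(\nu-n+1)=\nu$.

For large $e$ we can therefore choose forms $f_2,\dots,f_{n-1}$ and $h_0,\dots,h_{2^s}$ of degree $m$ over $\F_e$ with two properties. First, each tuple $(h_j,f_2,\dots,f_{n-1})$ is everywhere transversal and cuts out a smooth curve $D_j\subset U$. Second, for $j\ne j'$ the forms $h_j,h_{j'},f_2,\dots,f_{n-1}$ cut out on $X$ a finite reduced subscheme contained in $U$. By the pigeonhole principle we may assume that
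\[
	\mu\big(\Fr^e,\HH^1_c(\overline D_0,W_i)\big)\equiv\mu\big(\Fr^e,\HH^1_c(\overline D_1,W_i)\big)\pmod 2\qquad\text{for all }i.
\]

Set $f=(h_0h_1,f_2,\dots,f_{n-1})\in T(\F_e)$, so that $D_f=D_0\cup D_1$ is a nodal curve. Let $W$ be one of the $W_i$. The map
\[
	\HH^1_c(\overline D_f,W)\to\HH^1_c(\overline D_0,W)\oplus\HH^1_c(\overline D_1,W)
\]
is surjective. Its kernel comes from the stalks at the nodes, so it has weight $-1$. Hence $\mu(\Fr^e,\HH^1_c(\overline D_f,W))$ is even.

Choose a line $L\subset T$ over $\F_e$ that passes through $f$ and meets $T^\circ$. Let $g\in\pi_1(T^\circ)$ be the image of a Frobenius element in a decomposition group of $L$ at $f$. Consider the family of complete intersections in $\PP^\nu$ over $L$. The tuple $f$ is transversal at all its zeros on $X$ other than the nodes of $D_f$, so the vanishing cycles of $W$ are supported at those nodes. At a node $x$ they lie in degree $1$ and equal $W_x(-1)$ up to a character of order at most $2$ \cite[Expos\'e XV]{SGA7}. So there is an exact sequence
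\[
	0\to\HH^1_c(\overline D_f,W)\to\calH(W)\to\Phi,
\]
where inertia acts trivially on the first term and the eigenvalues of $g$ on $\Phi$ have weight $1$.

The generalized $1$-eigenspace of $g$ on $\calH(W)$ thus has even dimension and is fixed by inertia. It meets the kernel of $\calH(W)\to\calH_0(W)$ trivially, since the inertia invariants of that kernel have weights at most $-1$. Hence $\mu(g,\calH_0(W))$ is even.
\end{proof}

\begin{Proposition}\label{prop:Frobenius}
Let $W$ be a semisimple sheaf that is pure of weight $-1$, and suppose that $r(W_i)$ is even for each irreducible constituent $W_i$. For every $N\ge1$, the closed points $t\in T^\circ$ such that $\deg t\equiv1\pmod N$ and $\mu(\Fr_t,\calV(W))=0$ are Zariski dense.
\end{Proposition}

\begin{proof}
We may replace $N$ by a multiple. So assume that it is divisible by the number of geometric constituents of each $W_i$, and by the order of each root of unity that is an eigenvalue of $\Fr$ on some $\HH^{2n-1}_c(\Ubar,W_i)(n-1)$. Choose $g$ as in Lemma~\ref{lem:reducible}, with $e\equiv1\pmod N$. By Proposition~\ref{prop:moments}(1),
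\[
	\mu(g,\calV(W_i))=\mu(g,\calH_0(W_i))-r(W_i),
\]
which is even.

Let $G$ be the identity component of the geometric monodromy group of $\calV(W)$. It surjects onto the corresponding group for each $\calV(W_i)$. By Proposition~\ref{prop:coset}, no function $x\mapsto\det(1-gx,\calV(W_i))$ vanishes identically on $G$, so neither does their product. The elements of $G$ that come from the geometric fundamental group are Zariski dense. It follows that the set of $h\in\pi_1(T^\circ)$ of degree $1$ modulo $N$ with $\det(1-h,\calV(W))\ne0$ is nonempty. This set is open and stable under conjugation, so Chebotarev's theorem gives the result.
\end{proof}

\subsection{Endomorphisms}

Let $\beta:B\to U$ be an abelian scheme with simple generic fiber. Let $\Delta=\End(B_K)\otimes\Q$, with center $F$ and $[\Delta:F]=\delta^2$. By the theorem of Zarhin and Mori \cite[Chapitre XII]{MB},
\[
	V_\ell B\simeq\bigoplus_{\lambda:F\to\Qlbar}W_\lambda^{\oplus\delta},
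\]
where the $W_\lambda$ are irreducible and pairwise nonisomorphic. Moreover, nonisogenous simple abelian varieties have no constituent in common.

For the $p$-adic arguments here and in Section~\ref{sec:points} we use rigid cohomology. The crystalline higher direct images under a smooth proper morphism to a smooth variety come from overconvergent $F$-isocrystals (\cite{Amb}, building on work of Shiho; see \cite{Etesse} for abelian schemes), and the forgetful functor is fully faithful \cite{Ked04}. The cohomology of such isocrystals satisfies finiteness and Poincar\'e duality \cite{Ked06}, the trace formula \cite{ELS}, and the same weight bounds as $\ell$-adic cohomology \cite{AC}.

\begin{Lemma}\label{lem:endo}
The integer $r(B):=r(W_\lambda)$ does not depend on $\ell$ or $\lambda$. If $\delta$ is even, then $r(B)$ is even.
\end{Lemma}

\begin{proof}
We may assume that $U$ is affine. A polarization identifies $V_\ell B$ with $R^1\beta_*\Qlbar(1)$. For a prime $\ell'\ne p$, let $H_{\ell'}$ be the generalized $q^n$-eigenspace of $\Fr$ on $\HH^{2n-1}_c(\Ubar,R^1\beta_*\Q_{\ell'})$. Define $H_p$ in the same way using rigid cohomology. It is a vector space over the fraction field $K_0$ of the Witt ring of $\F$. The algebra $\Delta$ acts on the right on all these spaces.

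For $a\in F$ and $e\ge1$, the trace formula in each theory gives
\[
	\sum_i(-1)^i\Tr(a\Fr^e,\HH^i_c)=\sum_{x\in U(\F_e)}\Tr(a\Fr_x,\HH^1(B_x)).
\]
The right side is a sum of traces of endomorphisms of abelian varieties, so it is rational and independent of the theory. The left side has the form $\sum_\alpha c_\alpha\alpha^e$, and by weights $-c_{q^n}$ is the trace of $a$ on $H_{\ell'}$ or $H_p$. This trace is therefore rational and independent of the theory. So $H_{\ell'}$ and $H_p$ are free of the same rank over $F\otimes\Q_{\ell'}$ and $F\otimes K_0$ respectively. This rank is $\delta\, r(W_\lambda)$ for every $\lambda$, which proves the first statement.

Suppose $\delta$ is even. Then $\Delta$ has even local index $\delta_v$ at some place $v$ of $F$. If $v$ lies over $\ell'\ne p$, the $v$-component of $H_{\ell'}$ is a $\Delta_v$-module of dimension $\delta\,r(B)$ over $F_v$. The dimension of such a module is divisible by $\delta\delta_v$, so $r(B)$ is even.

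Suppose $v$ lies over $p$. Let $\varphi$ be $p^{-n}$ times the semilinear Frobenius of $H_p$. Its $[\F:\F_p]$th power $\psi$ is linear and unipotent. On the graded pieces of the filtration by the kernels of the powers of $\psi-1$, the map $\varphi$ is a descent datum from $K_0$ to $\Q_p$ commuting with $\Delta$. We obtain a $\Delta\otimes\Q_p$-module that is free of rank $\delta\,r(B)$ over $F\otimes\Q_p$, and conclude as before.

Finally suppose $v$ is real. By Albert's classification \cite[Section 21]{Mum}, $\Delta$ is a totally definite quaternion algebra and the Rosati involution is its canonical involution. The Weil pairing on $W_\lambda\otimes\Qlbar^2$ is then the tensor product of an alternating form on $\Qlbar^2$ and a symmetric form $W_\lambda\times W_\lambda\to\Qlbar(1)$. So cup product gives a Frobenius invariant symplectic form on the geometric invariants of $\calH_0(W_\lambda)$. The eigenvalue $1$ of a symplectic matrix has even multiplicity, and $r(B)$ is even by Proposition~\ref{prop:moments}(1).
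\end{proof}

\subsection{Adjoining a point}

\begin{Lemma}\label{lem:flip}
Let $J/U$ be an abelian scheme. Let $\beta:U'\to U$ be an abelian scheme whose generic fiber is the product of the odd simple factors of $J_K$, one from each isogeny class. Then $r(W')$ is even for every irreducible constituent $W'$ of $\beta^*V_\ell J$.
\end{Lemma}

\begin{proof}
Since $\beta$ has a section, $W'=\beta^*W$ for an irreducible constituent $W$ of $V_\ell J$. Let $b$ be the relative dimension of $\beta$. We compute the order of
\[
	L(U',\beta^*W,z)=\prod_jL(U,W\otimes R^j\beta_*\Qlbar,z)^{(-1)^j}
\]
at $z=q^{1-n-b}$. By weights only $j=2b$ and $j=2b-1$ contribute. The first gives $r(W)$. The second contributes through $\HH^{2n}_c$ alone. Since $R^{2b-1}\beta_*\Qlbar(b-1)$ is dual to the Tate module of $U'/U$, it gives the multiplicity of $W$ in that Tate module.

Let $B$ be the simple factor of $J_K$ to which $W$ belongs. If $B$ is not odd, then $r(W')=r(B)$ is even. If $B$ is odd, then $r(W')=r(B)+\delta$, and $\delta$ is odd by Lemma~\ref{lem:endo}.
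\end{proof}

\section{Specialization of rational points}\label{sec:points}

\subsection{Line bundles}

Let $\phi:Y\to S$ be a smooth projective morphism, with $S$ smooth and geometrically connected over a finite field $E$, and let $s\in S(E)$. Morrow's theorem \cite[Theorem 1.4]{Morrow} states the following. If the crystalline class of $L\in\Pic(Y_s)\otimes\Q$ extends to a global section of the isocrystal $R^2\phi_{\mathrm{crys},*}\mathcal O\otimes\Q$, then it is the crystalline class of the restriction of an element of $\Pic(Y)\otimes\Q$.

\begin{Lemma}\label{lem:Pic}
Suppose that the generalized $1$-eigenspace of $\Fr_s$ on $\HH^2(\overline Y_s,\Q_\ell(1))$ is fixed by the geometric fundamental group of $S$. Then $\Pic(Y)\otimes\Q\to\Pic(Y_s)\otimes\Q$ is surjective.
\end{Lemma}

\begin{proof}
Let $\calE_\ell=R^2\phi_*\Q_\ell(1)$, and let $\calE_p$ be the corresponding overconvergent $F$-isocrystal. By \cite{KM} they have the same characteristic polynomials at all closed points, and they are pure of weight $0$. So their duals have the same $L$-function. By the trace formula and the weight bounds, this $L$-function determines the eigenvalues of Frobenius on $\HH_c^{2\dim S}$. By duality, Frobenius has the same characteristic polynomial on the geometric invariants of $\calE_\ell$ as on the horizontal sections of $\calE_p$.

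Both spaces inject into the fibers at $s$. Comparing multiplicities, we see that the generalized $1$-eigenspace in the fiber of $\calE_p$ consists of values of horizontal sections. It contains the class of every $L\in\Pic(Y_s)\otimes\Q$. By Morrow's theorem, $L$ differs from a restriction by a numerically trivial class. Over a finite field such a class is zero in $\Pic(Y_s)\otimes\Q$.
\end{proof}

\subsection{Jacobians}

We return to the family of Section~\ref{subsec:family}.

\begin{Proposition}\label{prop:Jacobian}
Let $\calC\to U$ be a smooth projective family of geometrically connected curves, with Jacobian $J$. There are a dense open $T'\subset T^\circ$ and an integer $N\ge1$ with the following property. If $t\in T'$ is a closed point of degree $1$ modulo $N$ and $\mu(\Fr_t,\calV(V_\ell J))=0$, then $J(K)\to J(\kk(D_t))$ has finite cokernel.
\end{Proposition}

\begin{proof}
By the Lang--N\'eron theorem \cite{LN}, $J(K\overline\F)\otimes\Q$ has finite dimension, so Frobenius acts on it with finite order $N$. For $e\equiv1\pmod N$ we then have $J(K\F_e)\otimes\Q=J(K)\otimes\Q$.

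The generic fiber of $\calC\times_U\calD\to T$ is a smooth surface. Over the perfect closure of $\kk(T)$ it has a smooth projective compactification \cite{Lip}. Spreading out, we obtain a dense open $T'\subset T^\circ$, a finite universal homeomorphism $T_1\to T'$ with $T_1$ smooth, and a smooth projective family of surfaces $\phi:Y\to T_1$ containing $Y^\circ=\calC\times_U\calD\times_TT_1$ as a fiberwise dense open subset. We may assume that the compactly supported cohomology sheaves of $Y^\circ/T_1$ are lisse. We identify the sheaves and closed points of $T_1$ with those of $T'$.

Let $\calR=R^2\phi_*\Qlbar(1)$, let $\calI\subset\calR$ be the image of the compactly supported cohomology of $Y^\circ$, and let $\calK=\calI^\perp$. Each stalk of $\calK$ is spanned by the classes of the boundary curves in the corresponding fiber. So $\calK$ has finite monodromy. By the Leray spectral sequence for $Y^\circ\to\calD\times_TT_1$, every constituent of $\calI$ is trivial or a constituent of $\calH(V_\ell J)$. As $\calI$ is pure of weight $0$, every constituent of $\calR/\calK\simeq\calI^\vee$ is geometrically constant or dual to a constituent of $\calV(V_\ell J)$.

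Let $t$ be as in the statement, with residue field $E$, and extend scalars to $E$. By hypothesis and geometric semisimplicity,
\begin{equation}\label{eq:fixed}
	\text{the generalized $1$-eigenspace of $\Fr_t$ on $\calR/\calK$ is geometrically invariant.}
\end{equation}
The decomposition group of $t$ and the kernel of the action on $\calK$ generate an open subgroup of $\pi_1(T_{1,E})$. Let $S\to T_{1,E}$ be the corresponding cover, and let $a$ be its degree. Then $S$ has an $E$-point over $t$, and $\calK$ is geometrically constant on $S$. Since $\calR$ is geometrically semisimple, \eqref{eq:fixed} shows that Lemma~\ref{lem:Pic} applies to $Y_S\to S$.

Let $P\in J(\kk(D_t))$. It is represented by an element $L\in\Pic(Y_t)\otimes\Q$ of degree $0$ on the fibers of $Y_t^\circ\to D_t$. By Lemma~\ref{lem:Pic}, $L$ extends to $Y_S$. Let $L'\in\Pic(Y_E)\otimes\Q$ be the norm of such an extension. The class of $L'|_{Y_t}$ is a sum of $a$ translates of the class of $L$ under $\pi_1(T_{1,E})$. Modulo $\calK$, the class of $L$ is fixed by $\Fr_t$, and hence by the whole group, by \eqref{eq:fixed}. So $L'|_{Y_t}-aL$ has class in $\calK$. The cycle class map is injective on $\Pic(Y_t)\otimes\Qlbar$, and therefore $L'|_{Y_t}-aL$ is a rational linear combination of boundary curves.

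The restriction of $L'$ to $Y_E^\circ$ thus defines an element of $J(\calD\times_TT_{1,E})\otimes\Q$ that specializes to $aP$. The function field of $\calD\times_TT_{1,E}$ is a finite purely inseparable extension of a purely transcendental extension of $KE$. Neither kind of extension changes the group of points of $J$ tensored with $\Q$. So this element lies in $J(KE)\otimes\Q=J(K)\otimes\Q$. The result follows because $J(\kk(D_t))$ is finitely generated.
\end{proof}

\subsection{Abelian varieties}

\begin{Proposition}\label{prop:nojump}
Let $A$ be an abelian variety over $K$. There is an abelian variety $B'/K$, a product of pairwise nonisogenous odd simple abelian varieties, whose function field $K'$ has a smooth affine model $U'\to U$ over $\F$ with the following property. The variety $A$ extends to an abelian scheme over $U'$. If $\calD\to T$ is the family of curves on $U'$, then for every $N\ge1$ the closed points $t\in T$ of degree $1$ modulo $N$ such that
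\[
	A(K')\to A(\kk(D_t))
\]
has finite cokernel are Zariski dense.
\end{Proposition}

\begin{proof}
As $K$ is infinite, $A$ is an isogeny factor of the Jacobian $J$ of a smooth projective geometrically connected curve over $K$ \cite[Theorem 10.1]{Milne}. It suffices to prove the statement about the cokernel for $J$. Shrink $U$ so that this curve, $A$ and the simple factors of $J$ have good reduction. Let $U'$ be a dense affine open subset of the abelian scheme in Lemma~\ref{lem:flip}. That lemma shows that Proposition~\ref{prop:Frobenius} applies to $V_\ell J$ on $U'$. Now apply Proposition~\ref{prop:Jacobian}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
In the notation of Proposition~\ref{prop:nojump}, every rational map from $B'$ to $A$ is a translate of a homomorphism. So $A(K')=A(K)\oplus\Hom_K(B',A)$, and $\rank\Hom_K(B',A)\le\rank\Hom_K(B,A)$. For general $t$ the map $D_t\to U$ is nonconstant and its image meets any given dense open subset. The closure $D$ of the image is an integral curve with $A(\kk(D))\subset A(\kk(D_t))$.
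\end{proof}

\section{Specialization of torsors}\label{sec:torsors}

Once the rank is controlled, only finitely many finite covers remain to be considered. The argument is a variant of the one used for N\'eron's specialization theorem \cite[Section 11.1]{Serre}.

\begin{proof}[Proof of Theorem~\ref{thm:curves}]
Take $\F$ to be the constant field of $U$. We may shrink $U$. A point on a torsor gives a point on each of its multiples, so we may assume that each $V_i$ has prime order $l_i$ in $\HH^1(K,A)$. We allow $l_i=p$.

Let $K'=\kk(B')$ and $U'$ be as in Proposition~\ref{prop:nojump}. Since $B'$ has a smooth $K$-point and $V_i$ is proper, the Lang--Nishimura lemma gives $V_i(K')=\emptyset$. The group $M=A(K')$ is finitely generated \cite{LN}, and its elements extend to sections over $U'$.

Fix $V=V_i$ and $l=l_i$. After shrinking $U$, there is a finite morphism $\theta:V\to A$ such that $\theta(v+x)=\theta(v)+lx$ for $x\in A$. As $a$ runs over a set of representatives of $M/lM$, consider the finite $U'$-schemes
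\[
	Z_a=[l]^{-1}(a)\subset A_{U'}\qquad\text{and}\qquad Z'_a=\theta^{-1}(a)\subset V_{U'}.
\]
There are finitely many of these as $i$ and $a$ vary. By Proposition~\ref{prop:nojump} we can choose a closed point $t$ such that the conclusion of Lemma~\ref{lem:Bertini} holds for all of them, $u$ is nonconstant on $D_t$, and the map from $M$ to $M_t=A(\kk(D_t))$ has finite cokernel.

This cokernel has no $l$-torsion. Indeed, suppose $x\in M_t$ and $lx$ comes from $M$. After subtracting an element of $M$ from $x$, we may assume that $x$ is a point of some $Z_a$. It then comes from $M$ by the choice of $t$. The cokernel thus has order prime to $l$, and $M/lM\to M_t/lM_t$ is surjective.

Suppose that $v\in V(\kk(D_t))$. We can write $\theta(v)=a+lx$, with $a$ one of our representatives and $x\in M_t$. Then $v-x$ is a $\kk(D_t)$-point of $Z'_a$. By the choice of $t$, the scheme $Z'_a$ has a section over $U'$. This contradicts $V(K')=\emptyset$. So no $V_i$ has a $\kk(D_t)$-point, and we take $D$ to be the closure of the image of $D_t$ in $U$.
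\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Sha}]
As we may remove finitely many points from $C$, it is enough to find one point $c$. Let $V_1,\dots,V_s$ represent the nonzero elements of $H$. Choose a smooth variety $S$ over a finite field with function field $k$, and a smooth morphism $U\to S$ whose generic fiber is a dense open subset of $C$. We may assume that $A$ extends to an abelian scheme over $U$ and that the $V_i$ extend to projective torsors. Since $k$ is infinite, $\dim U\ge2$, and we may assume that $S$ has a nonconstant regular function $u$.

Let $D$ be the curve given by Theorem~\ref{thm:curves}, let $z$ be its generic point, and let $y$ be the image of $z$ in $S$. Since $u$ is nonconstant on $D$, the point $z$ is a closed point of the smooth curve $U_y$. Choose $w\in\mathcal O_{U,z}$ that restricts to a uniformizer of $U_y$ at $z$. The local ring $R=\mathcal O_{U,z}/(w)$ is regular, and it is flat over $\mathcal O_{S,y}$. Its fraction field is therefore the residue field $\kk(c)$ of a closed point $c\in C$.

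If $V_i(K_c)\ne\emptyset$, then $V_i(\kk(c))\ne\emptyset$ by properness. Since $R$ is regular, the Lang--Nishimura lemma then gives a point of $V_i$ over the residue field $\kk(D)$ of $R$. This contradicts the choice of $D$. Hence $H\to\HH^1(K_c,A)$ is injective. As $\HH^1(K,A)$ is a torsion group, it follows that $\Sha(C,A)=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:GHMS}]
For all but finitely many closed points $c$, the morphism $X\to C$ is smooth along $X_c$. By hypothesis $X_c$ has a $\kk(c)$-point, which lifts to a $K_c$-point by Hensel's lemma. By Theorem~\ref{thm:Sha} the generic fiber has a $K$-point. It extends to a section because $X\to C$ is proper.
\end{proof}

\section{Examples}

\subsection{Elliptic curves}

Let $E$ be a nonisotrivial elliptic curve over $K=\F(x,y)$. Then $\End(E)=\Z$, and $r(E)$ is the order of vanishing of $L(U,V_\ell E,z)$ at $z=q^{-1}$. By Theorem~\ref{thm:rank} there are infinitely many integral plane curves $D$ over $\F$ such that
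\[
	\rank E(\kk(D))\le
	\begin{cases}
		\rank E(K)&\text{if $r(E)$ is even,}\\
		\rank E(K)+1&\text{if $r(E)$ is odd.}
	\end{cases}
\]
The bound is in terms of the Mordell--Weil rank of $E$, although the equality of this rank with $r(E)$ is an open case of the Tate conjecture. For a genus one curve $V/K$ with Jacobian $E$, apply Theorem~\ref{thm:Sha} with $k=\F(x)$ and $H=\langle V\rangle$. We find infinitely many $c$, algebraic over $k$, such that the fiber of $V$ at $y=c$ has the same period over $k(c)$ as $V$ has over $K$.

\subsection{A base of dimension one}

Theorem~\ref{thm:curves} has no analogue in which curves are replaced by closed points. By Lang's theorem every torsor under an abelian variety over a finite field is trivial. So any torsor under an abelian scheme over a variety over $\F$ has a point on each closed fiber. In particular, Theorem~\ref{thm:Sha} fails for every nonzero $H$ when $k$ is finite.

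\end{document}
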